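\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[A lattice gas heated from below]{Hydrodynamics of a lattice gas heated
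from below: the no-slip condition and the onset of convection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a three-dimensional stochastic lattice gas whose collisions conserve
mass, momentum and energy. The gas is enclosed between two impermeable walls,
heated from below and subject to weak gravity. We prove that on the diffusive
scale its empirical fields concentrate, for all times, on Leray--Hopf solutions
of the Oberbeck--Boussinesq equations with the no-slip boundary condition. We
then prove that the stationary measure undergoes the Rayleigh--B\'enard
transition. Up to the critical Rayleigh number it converges to the conduction
state. Just above it, with probability exponentially close to one, the gas
convects, with an amplitude of the order of the square root of the distance to
the threshold.
\end{abstract}
\maketitle

\section{Introduction}

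A layer of fluid heated from below is kept out of equilibrium by its
boundaries. If the temperature difference is small, the fluid stays at rest and
conducts heat. Beyond a threshold it starts to move, and the symmetry under
horizontal translations is lost. The macroscopic theory of this transition
starts from the Oberbeck--Boussinesq equations and the no-slip condition. For a
system of particles, the equations, the boundary condition and the transition
all have to be proved. The last is a statement about a stationary measure which
is not explicit and which, at every finite size, is unique and translation
invariant.

In this paper we give such a proof for a lattice gas in a three-dimensional
slab of height $N$. Particles carry one of finitely many velocities, perform
asymmetric simple exclusion with drift equal to their velocity, and collide.
A particle that hits a wall is sent back, and the walls exchange energy, but no
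mass, with the gas. The asymmetry and the collision rates are of order one. The
temperatures of the walls differ by $O(N^{-1})$, gravity is $O(N^{-2})$, and
time is speeded up by $N^2$. In this scaling the Reynolds and Rayleigh numbers
stay finite.

Our first result is that the velocity $u$ and the deviation $\theta$ from the
linear temperature profile solve
\begin{equation}\label{OB}
\left\{\begin{aligned}
&\partial_tu+k\,u\cdot\nabla u+\nabla p=\mathcal Vu+\beta g\,\theta e_3,
  \qquad \dv u=0,\\
&\partial_t\cM\theta+k\,u\cdot\nabla\theta=\kappa\Delta\theta+kb\,u_3,\\
&u=0,\quad\theta=0\quad\text{on the walls}.
\end{aligned}\right.
\end{equation}
Here $g$ measures gravity, $b$ is the temperature difference, and the viscous
operator $\mathcal V$ and the conductivity $\kappa$ are given by a Green--Kubo
formula. The operator $\cM$ subtracts a fraction of the spatial mean. It
appears because the mass is fixed, as was found in \cite{BFO} for the low Mach
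number limit of the compressible equations. No regularity of the solution is
assumed. Our second result describes the stationary measure. For every
temperature difference it concentrates on the attractor of \eqref{OB}. The
conduction state always belongs to this attractor, but we show that the
particle system abandons it when the critical Rayleigh number is crossed.

The incompressible limit of lattice gases originates with Esposito, Marra and
Yau \cite{EMY1,EMY2}, who obtained smooth solutions of the viscous Burgers and
Navier--Stokes equations. Quastel and Yau \cite{QY} obtained global weak
solutions and large deviations, and Benois, Esposito and Marra \cite{BEM} added
conservation of energy. Weakly asymmetric models are treated in
\cite{BL,MTX}. All these works have periodic boundary conditions. Boundaries
were introduced in this scaling by Benois, Esposito, Marra and Mourragui
\cite{BEMM}, whose paper is our starting point. They derive the viscous Burgers
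equation for one species of particles between two reservoirs, and observe that
their method does not reach the stationary measure. A weakly asymmetric gas
with velocities and reservoirs is studied in \cite{Si}; its limit is a parabolic
system. The B\'enard problem has been treated starting from the Boltzmann
equation \cite{ELM,AEMN}. We know of no earlier derivation, from a stochastic
particle system, of \eqref{OB} or of convection in the stationary state.

There are four difficulties. The first is the flux of entropy through the
walls. As in \cite{BEMM}, its divergent part is cancelled by the boundary
dynamics. The rest is handled, uniformly in time, by a microscopic version of
the background method \cite{DC}. The second is the presence of sound waves. We
show that the walls suppress them, as they do in continuum models \cite{DGLM}.
The third is that locating the threshold requires the energy inequality with
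the exact transport coefficients. We obtain it by computing the entropy
production to second order; a related link between large deviations and energy
balance is found in \cite{GHW}. The fourth is that no law of large numbers can
exclude an unstable equilibrium. For this reason all our estimates are proved
for the process conditioned on an arbitrary event of probability $e^{-o(N)}$.
This permits an argument in the manner of Freidlin and Wentzell \cite{FW}.

A remark on the technique. The multiscale replacement of the currents follows
the idea of \cite{QY}, carried out with flows as in \cite{JM}. The
fluctuation--dissipation equation is solved by a decomposition in degrees, as
in \cite{LaY,EMY2,SVY}. We need versions adapted to our model and to the walls,
and we prove them. Apart from textbook facts, the only result we import is the
logarithmic Sobolev inequality of \cite{LeY}.

Section 2 contains the model and the results. In Section 3 we bound the
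entropy, in Section 4 we derive the macroscopic equations, and in Section 5 we
study the stationary measure. The estimates used in these sections are proved
in Section 6. Section 7 contains some comments.

\section{Notations and results}

Fix an integer $L\ge1$, a density $0<\rho\le1/5$ and parameters $g,b>0$. The
numbers $h=\rho(1-\rho)$, $h'=h(1-2\rho)$ and $h''=h(1-6h)$ are positive. Let
\[
\Omega=(\R/L\Z)^2\times(0,1),\qquad
\Lambda_N=(\Z/LN\Z)^2\times\{0,\dots,N\}.
\]
The sites with $x_3\in\{0,N\}$ form the walls.

We use the nineteen velocities $v\in\Z^3$ with $|v|^2\le2$, as in \cite{HLF},
with multiplicities. A \emph{channel} is a pair $\sigma=(v,n)$, where $n$ takes
$12$, $50$ or $25$ values according as $|v|^2=0$, $1$ or $2$. Let $\Sigma$ be
the set of channels and $\bar\sigma=(-v,n)$. We regard $v$ and
$\psi=|v|^2-5/3$ as functions on $\Sigma$. Summing over $\Sigma$,
\begin{equation}\label{moments}
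\begin{gathered}
\sum1=612,\quad\sum\psi=-120,\quad\sum\psi^2=200,\quad\sum v_1^2=300,\\
\sum v_1^2\psi=0,\quad\sum v_1^2\psi^2=\tfrac{200}3,\quad
\sum v_1^4=3\sum v_1^2v_2^2=300.
\end{gathered}
\end{equation}
The multiplicities are chosen to give the convection terms in \eqref{OB} their
usual form.

A \emph{slot} is a pair $s=(x,\sigma)\in\Lambda_N\times\Sigma$. A configuration
$\eta$ gives each slot an occupation number $\eta_s\in\{0,1\}$, and $\tau_x$
denotes the shift. The generator is
\[
\cl_N=N^2(\cl_{ex}+\cl_{col}+\cl_w)+g\,\cl_{gr}.
\]
Its four parts act as follows; jumps to occupied slots are suppressed.

\smallskip\noindent
\emph{Motion, $\cl_{ex}$.} For each unit vector $e$ of $\Z^3$, a particle in
$(x,\sigma)$ jumps to $(x+e,\sigma)$ at rate $1+\frac12e\cdot v$. If
$x+e\notin\Lambda_N$, the target is $(x,\bar\sigma)$ instead.

\smallskip\noindent
\emph{Collisions, $\cl_{col}$.} Take a site and two disjoint pairs of channels
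with the same sums of $v$ and of $|v|^2$. If one pair is full and the other
empty, their contents are swapped at rate one.

\smallskip\noindent
\emph{Heating, $\cl_w$.} A particle at a wall site jumps to any other channel
$\sigma'$ of that site at rate $\exp(\vartheta_w|v(\sigma')|^2/N)$. Here
$\vartheta_w=b$ at the bottom and $\vartheta_w=0$ at the top.

\smallskip\noindent
\emph{Gravity, $\cl_{gr}$.} Let $\sigma_1=(e_3,1)$ and $\sigma_2=(e_3,2)$. At
each site with $x_3<N$, a particle jumps from $\sigma_1$ to $\bar\sigma_1$ at
rate $\tau_x\gamma$, where
\[
\gamma=\eta_{0,\sigma_1}(1-\eta_{0,\bar\sigma_1})\,
       \eta_{0,\bar\sigma_2}(1-\eta_{0,\sigma_2}).
\]
The last two factors prevent the force from producing a friction.

\smallskip
The space of collision invariants is
$\cI=\mathrm{span}\{1,v_1,v_2,v_3,\psi\}\subset\R^\Sigma$. Indeed, collisions
that only change the labels $n$ show that an invariant depends on $v$ alone.
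The collisions $(e_i,-e_i)\to(e_j,-e_j)$ and
$(\pm e_i,\pm e_j)\to(\pm e_i\pm e_j,0)$ then determine it. We write elements
of $\cI$ as $\pi+u\cdot v+\vartheta\psi$, and call $\pi$, $u$, $\vartheta$ the
pressure, velocity and temperature components.

For $\lambda:\overline\Omega\to\R^\Sigma$, let $\nu_\lambda$ be the product
measure in which the odds that $(x,\sigma)$ is occupied are
$\frac{\rho}{1-\rho}e^{\lambda_\sigma(x/N)}$. We put $\nu=\nu_0$. For
$G:\overline\Omega\to\R^\Sigma$ the empirical field is
\[
X_G(\eta)=\frac1{hN^2}\sum_{x,\sigma}G_\sigma(x/N)(\eta_{x,\sigma}-\rho).
\]
Under $\nu_{\zeta/N}$ it converges to
$\langle\zeta,G\rangle=\int_\Omega\sum_\sigma\zeta_\sigma G_\sigma$.

The constants and operators in \eqref{OB} are
\[
k=\frac{h''}{3h},\quad\beta=\frac{2h'}{225},\quad
\cM\theta=\theta-\frac2{17}\theta_\Omega,\quad
(\mathcal Vu)_i=D\Delta u_i+D'\partial_i^2u_i,
\]
where $\theta_\Omega$ is the mean of $\theta$. The coefficients $D,D',\kappa$
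depend only on $\rho$ and are defined after \eqref{GK}. They satisfy
$\kappa\ge1$ and
$\mathfrak a(u):=-\int u\cdot\mathcal Vu\ge\|\nabla u\|^2$ for divergence-free
$u\in H_0^1$.

A \emph{Leray--Hopf solution} is a distributional solution of \eqref{OB} which
is weakly continuous in $L^2$, is locally square integrable in time with values
in $H_0^1$, and satisfies
\begin{equation}\label{LH}
\tfrac12\|u(t)\|^2+\int_s^t\mathfrak a(u)
\le\tfrac12\|u(s)\|^2+\beta g\int_s^t\!\!\int_\Omega\theta u_3
\end{equation}
for almost every $s$ and all $t>s$. When initial data are prescribed, we also
require \eqref{LH} for $s=0$. The conduction profile, and the field associated
with $(u,\theta)$, are
\begin{gather*}
\bar\zeta=\bar\pi+b(1-x_3)\psi,\qquad
\bar\pi=\frac{5b}{51}-\frac{gh^2}{150h'}\Bigl(x_3-\frac12\Bigr),\\
\zeta[u,\theta]=\bar\zeta+\tfrac{10}{51}\theta_\Omega+u\cdot v+\theta\psi .
\end{gather*}
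The constants are such that $\langle\zeta[u,\theta],1\rangle=0$.

\begin{thm}\label{th1}
Let $u_0,\theta_0$ be smooth, with $\dv u_0=0$ and $u_0\cdot e_3=0$ on the
walls. Start the process from $\nu_{\zeta[u_0,\theta_0]/N}$. Let $T,\delta>0$
and let $G_1,\dots,G_n$ be smooth. There is $c>0$ such that, for large $N$,
with probability at least $1-e^{-cN}$ there is a Leray--Hopf solution
$(u,\theta)$ with data $(u_0,\theta_0)$ for which
\[
\sum_{j=1}^n\int_0^T\bigl|X_{G_j}(\eta_t)
-\langle\zeta[u(t),\theta(t)],G_j\rangle\bigr|^2dt<\delta .
\]
\end{thm}

We turn to the stationary state. Let $M_N$ be the integer part of $\rho$ times
the number of slots. The process is irreducible on the configurations with
$M_N$ particles. Its stationary measure $\mu_N$ on this set is therefore
unique, and invariant under horizontal translations.

Put
\[
R=\sqrt{k\beta gb},\qquad z=(u,\tilde\theta),\qquad
\tilde\theta=\sqrt{\beta g/kb}\;\theta,\qquad
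|z|^2=\|u\|^2+\int\tilde\theta\,\cM\tilde\theta .
\]
Up to a fixed factor, $R^2$ is the Rayleigh number. The critical value
$R_c\in(0,\infty)$ is the largest number for which
\[
\mathfrak q(z)=\mathfrak a(u)+\kappa\|\nabla\tilde\theta\|^2
-2R_c\int u_3\tilde\theta
\]
is nonnegative on pairs in $H_0^1$ with $\dv u=0$. It is the threshold of
linear instability of the conduction state \cite{Jo}. By compactness, the
kernel $\cN$ of $\mathfrak q$ is nontrivial and finite-dimensional. Its
elements are trigonometric polynomials in $x_1,x_2$ with smooth coefficients.
They have zero horizontal mean, because a horizontal mean has $u_3=0$. Take an
orthonormal basis $(U^j,\Theta^j)$ of $\cN$. The order parameter $a^N$ is the
vector with components
\[
a_j^N=X_{G^j},\qquad
G^j=\tfrac1{300}U^j\cdot v+\tfrac1{200}\sqrt{\beta g/kb}\;\Theta^j\psi .
\]
It is the empirical version of the projection of $z$ on $\cN$. Finally, let
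$\mathbb A$ be the set of values of the Leray--Hopf solutions which are defined
for all $t\in\R$ and bounded in $L^2$. We call these \emph{entire} solutions.

\begin{thm}\label{th2}
There are positive constants $g_0,\ve_0,c,C$, depending only on $\rho$ and $L$,
such that the following holds for $g\le g_0$ and all $b>0$.
\begin{enumerate}
\item For smooth $G_1,\dots,G_n$, the distance from $(X_{G_j})_j$ to the set
$\{(\langle\zeta[u,\theta],G_j\rangle)_j:(u,\theta)\in\mathbb A\}$ tends to
zero in $\mu_N$-probability.
\item If $R\le R_c$, then $X_G\to\langle\bar\zeta,G\rangle$ in
$\mu_N$-probability for every smooth $G$.
\item If $R_c<R<R_c+\ve_0$, there is $c'>0$ such that for large $N$
\[
\mu_N\Bigl(c\sqrt{R-R_c}\le|a^N|\le C\sqrt{R-R_c}\Bigr)\ge1-e^{-c'N}.
\]
Moreover every $z\in\mathbb A$ is within distance $C(R-R_c)$ of $\cN$.
\end{enumerate}
\end{thm}

The bound on $g$ does not restrict $R$, since $b$ is arbitrary. By translation
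invariance $a^N$ has mean zero under $\mu_N$ for large $N$. In case (3) the
stationary measure thus has long-range order and obeys no law of large numbers:
a typical configuration carries a macroscopic convection pattern, placed at
random.

\section{Bounds on the entropy}

We first state three estimates on arbitrary probability densities, to be proved
in Section 6. We then apply them to the evolution of the entropy.

The transitions of $\cl_{ex}$, $\cl_{col}$ and $\cl_w$ are involutions $m$ of
the configuration space which preserve $\nu$. We call them exchanges,
collisions and wall moves. Put $\nabla_m\Phi=\Phi\circ m-\Phi$. For a wall
move let $r_m(\eta)$ be its rate, with $r_m(\eta)=1$ if $m\eta=\eta$. For a
density $f$ with respect to $\nu$, define the convex functionals
\[
\cH=\frac1N\nu(f\log f),\qquad
\cD=N\sum_{ex,\,col}\|\nabla_m\sqrt f\|_\nu^2
   +N\sum_{wall}\|\nabla_m\sqrt{r_mf}\|_\nu^2 ,
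\]
where $\|\cdot\|_\nu$ is the norm of $L^2(\nu)$. For functions on $\Lambda_N$,
$\|\cdot\|_p$ is the $L^p$ norm with weight $N^{-3}$ per site. Subadditivity of
the entropy, Pinsker's inequality and the entropy inequality give
\begin{equation}\label{basic}
\|NE_f\tau_\cdot w\|_2^2\le C\cH,\qquad
E_fX_G^2\le C(\cH+N^{-1})\|G\|_2^2,
\end{equation}
for local $w$ with $\nu(w)=0$. A change of variables and Schwarz's inequality
give
\begin{equation}\label{ibp}
|E_fY|\le\|\nabla_m\sqrt f\|_\nu\,\|Y\sqrt f\|_\nu
\qquad\text{if }Y\circ m=-Y .
\end{equation}

Let $\xi_s=(\eta_s-\rho)/\sqrt h$ and $\xi_A=\prod_{s\in A}\xi_s$. These
monomials are orthonormal, and $|A|$ is called the degree. For local $w$ and
constant $\lambda\in\cI$ put $\tilde w(\lambda)=\nu_\lambda(w)$. We write
$\tilde w'$ and $\tilde w''$ for the differentials at $0$. Let $\cG$ be the
space of local $w$ with $\tilde w(0)=0$ and $\tilde w'=0$. Equivalently,
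$\nu(w)=0$ and the part of degree one, $\sum_y\lambda_y\cdot\xi_y$, satisfies
$\sum_y\lambda_y\perp\cI$. We call $w$ \emph{odd} if it changes sign when every
$\sigma$ is replaced by $\bar\sigma$. We set
\[
w^N(x)=N^2E_f\tau_xw
\]
when $\tau_xw$ depends only on sites of $\Lambda_N$, and $w^N(x)=0$ otherwise.

Let $A$ have $n\ge2$ elements and let $\ell$ be a power of $2$. Define $Y^A_\ell$
as the product, over $j\le n$, of the averages of $\xi$ in the channel of the
$j$-th element of $A$ over the cubes
\[
4^j\ell e_1+[0,\ell)^2\times\pm[0,\ell).
\]
In $\tau_xY_\ell^A$ we take the sign $+$ if $x_3\le N/2$, and $-$ otherwise.

\begin{lem}\label{repl}
Let $w\in\cG$ and $|A|\ge2$. There are $C,\delta_0>0$, depending only on
$w,A,\rho,L$, such that for large $N$ and all $f$:

\noindent{\rm(a)} $\|w^N\|_1\le C(1+\cH)^{1/2}\cD^{1/2}+C(1+\cH)$ and
$\|w^N\|_{3/2}\le C(1+\cH+\cD)$.

\noindent{\rm(b)} If $w$ is odd and $N^{-1}\le\delta\le\delta_0$, then
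\[
\delta^{-1}\|w^N1_{\{x_3\le\delta N\}}\|_1
\le C\delta^{-1/2}\cD^{1/2}+C\delta^{1/3}(\cH+\cD).
\]

\noindent{\rm(c)} If $\ell<\ell'\le\delta_0N$, then
$\|(Y^A_\ell-Y^A_{\ell'})^N\|_1
\le C(\ell^{-1/2}+\ell'N^{-1}\cH^{1/2})\cD^{1/2}$.
\end{lem}

Let $\bK$ be the space of fields in $H^1(\Omega;\cI)$ whose velocity and
temperature components vanish on the walls. The \emph{profile} of $f$ is the
function $x/N\mapsto h^{-1}NE_f(\eta_{x,\cdot}-\rho)$, interpolated
multilinearly.

\begin{lem}\label{prof}
If $\cH+\cD\le K$ along a sequence of densities, their profiles are bounded in
$H^1$ by a constant $C(K)$, and their limit points belong to $\bar\zeta+\bK$.
The same holds in $L^2(0,T;H^1)$ for time-dependent densities with
$\sup_t\cH+\int_0^T\cD\le K$.
\end{lem}

\begin{lem}\label{lsi}
{\rm(a)} If $f$ is carried by configurations with $M_N$ particles and $N$ is
large, then $\cH\le C_0\cD+C$, with $C_0$ depending only on $\rho$ and $L$.

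\noindent{\rm(b)} Cut $\Lambda_N$ into boxes $B$ with sides $\delta N+O(1)$,
where $1/\delta$ is an integer. Let $\rho_{B,\sigma}$ be the density of channel
$\sigma$ in $B$, and let $\mathsf i$ be the Bernoulli$(\rho)$ rate function.
Then
\[
\cH\le\frac1NE_f\sum_{B,\sigma}|B|\,\mathsf i(\rho_{B,\sigma})+C\delta^2\cD
+CN^2P_f\Bigl(\max_{B,\sigma}|\rho_{B,\sigma}-\rho|>\frac\rho2\Bigr)+o(1).
\]
\end{lem}

We now consider the dynamics. For use in Section 5, we allow $g$ to be replaced
in $\cl_N$ by $g-150F(t,x/N)/(hN)$, with $F$ smooth. This will add the force
$Fe_3$ to \eqref{OB}, and the term $\int\!\!\int Fu_3$ to \eqref{LH}. Let $P^N$
be the law of the process. A sequence of events is \emph{negligible} if
$\limsup N^{-1}\log P^N<0$, and \emph{visible} if $N^{-1}\log P^N\to0$. A
sequence which is not negligible has a visible subsequence. Path laws $Q^N$ are
\emph{admissible} if $Q^N\le e^{o(N)}P^N$; conditioning on visible events
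produces such laws. Initial laws $\mu^N$ are \emph{tame} if there is $K$ such
that $\limsup\cH\le K$ along every sequence of probability measures bounded by
$e^{o(N)}\mu^N$. By the entropy inequality, $\nu_{\zeta/N}$ is tame for
smooth $\zeta$.

Let $Q=Q^N$ be admissible, with marginals $Q_t=f_t\nu$. Let $J_t(\eta,\eta')$
be its expected rate of jumps from $\eta$ to $\eta'$, and let $r(\eta,\eta')$
be the rates of $\cl_N$. The formula for the relative entropy of jump processes
and Jensen's inequality give
\[
\int I_t\,dt\le H(Q|P^N)=o(N),\qquad
I_t=\sum_{\eta,\eta'}\Bigl(J_t\log\frac{J_t}{Q_tr}-J_t+Q_tr\Bigr).
\]
For every function $y(\eta,\eta')$, Young's inequality gives
\begin{equation}\label{young}
\sum J_t\,y\le I_t+\sum Q_t\,r\,(e^y-1).
\end{equation}

We draw two consequences. First, suppose that on the support of $Q_t$ a
function $\Phi$ changes by $O(N^{-2})$ in the jumps due to gravity and by
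$O(N^{-3})$ in all other jumps. Then
\begin{equation}\label{mean}
\int_0^T\Bigl|\frac d{dt}E_{f_t}\Phi-E_{f_t}\cl_N\Phi\Bigr|dt\to0 .
\end{equation}
Indeed, \eqref{young} with $y=\pm\delta N(\Phi(\eta')-\Phi(\eta))$ bounds the
integral by $o(1)/\delta+C\delta$.

Second, take a reference profile $\chi=\bar\pi+\vartheta_*(x_3)\psi$, with
$\vartheta_*$ Lipschitz, $\vartheta_*(0)=b$ and $\vartheta_*(1)=0$. Put
$\hat\nu=\nu_{\chi/N}$, $\hat f=Q_t/\hat\nu$ and
$\hat\cH=N^{-1}H(Q_t|\hat\nu)$. By the entropy inequality, $\cH\le2\hat\cH+C$
and $\hat\cH\le2\cH+C$. For $0<\ve\le1/2$, use \eqref{young} with
$y=\ve\log(\hat f(\eta')/\hat f(\eta))$, adding first a small constant to
$\hat f$ if it has zeros. We obtain
\begin{equation}\label{ent}
\frac d{dt}\hat\cH+\cP_\ve\le\cS+\frac{I_t}{\ve N}.
\end{equation}
The source is $\cS=N^{-1}E_{f_t}\cl_N^*1$, with the adjoint taken in
$L^2(\hat\nu)$. The production is
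\begin{gather*}
\cP_\ve=\frac1N\sum_{\eta,\eta'}\hat\nu(\eta)r(\eta,\eta')
\Psi_\ve(\hat f(\eta),\hat f(\eta')),\\
\Psi_\ve(s,s')=\ve^{-1}\bigl[(1-\ve)s+\ve s'-s^{1-\ve}s'^{\,\ve}\bigr]\ge0 .
\end{gather*}
Note that $\Psi_{1/2}=(\sqrt{s'}-\sqrt s)^2$. Collisions and wall moves are
reversible for $\hat\nu$, and an exchange changes $\hat\nu$ by a factor
$1+O(N^{-2})$. Hence
\begin{equation}\label{PD}
\cP_{1/2}\ge c\,\cD-C,
\end{equation}
with an absolute constant $c>0$.

To compute the source, introduce the currents
\[
W_{i,\sigma}=v_i\bigl[(1-2\rho)(\eta_{0,\sigma}-\rho)
-(\eta_{0,\sigma}-\rho)(\eta_{e_i,\sigma}-\rho)\bigr],\qquad
W(P)=\sum_{i,\sigma}P_{i,\sigma}W_{i,\sigma}.
\]
Let $\gamma^*$ be $\gamma$ with $\sigma_1$ and $\bar\sigma_1$ interchanged. For
$\lambda=\pi+u\cdot v+\vartheta\psi$,
\begin{equation}\label{means}
\begin{gathered}
\tilde W_{i,\sigma}=v_i\bigl(h'\lambda_\sigma+\tfrac12h''\lambda_\sigma^2\bigr)
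+O(|\lambda|^3),\\
\tilde\gamma=h^2+2hh'(\pi-\tfrac23\vartheta)+O(|\lambda|^2),\qquad
\tilde\gamma^*=e^{-2u_3}\tilde\gamma .
\end{gathered}
\end{equation}
By \eqref{moments}, the functions
\[
w_1=-\sum_\sigma\psi W_{3,\sigma},\qquad
w_2=\gamma^*-\gamma+\frac{h^2}{150h'}\sum_\sigma W_{3,\sigma}
\]
belong to $\cG$, and $w_1$ is odd.

Consider a bond from $x$ to $y=x+e_i$ in one channel, along which $\chi/N$
increases by $\delta$. With $p_\pm=1\pm v_i/2$, its contribution to
$\cl_{ex}^*1$ is
\[
\eta_y(1-\eta_x)(p_+e^{-\delta}-p_-)+\eta_x(1-\eta_y)(p_-e^{\delta}-p_+).
\]
The term of order zero in $\delta$ is $v_i(\eta_y-\eta_x)$. It telescopes, and
the jumps $\sigma\to\bar\sigma$ at the walls cancel exactly what is left. Write
$\dot\chi$ for the discrete derivative in $x_3/N$, so that
$\delta=N^{-2}\dot\chi_\sigma$ on vertical bonds. Expanding to second order,
\begin{equation}\label{source}
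\begin{split}
\cS=\frac1N\sum_{x_3<N}E_{f_t}\tau_x\Bigl[&\dot\vartheta_*w_1+gw_2
-\frac{150F}{hN}(\gamma^*-\gamma)+\frac1{N^2}\sum_\sigma\dot\chi_\sigma^2
\omega_\sigma\\
&+\sum_\sigma\dot\chi_\sigma\bigl(1+\tfrac{1-2\rho}2v_3\bigr)
(\eta_{0,\sigma}-\eta_{e_3,\sigma})\Bigr]+O(N^{-2}).
\end{split}
\end{equation}
Here $\omega_\sigma$ is a local function with $\nu(\omega_\sigma)=h$, and the
coefficients are evaluated at $x/N$.

\begin{prop}\label{apriori}
{\rm(a)} If the initial laws are tame, there is $K_T$ such that every
admissible sequence satisfies
\[
\limsup_N\Bigl[\sup_{t\le T}\cH+\int_0^T\cD\,dt\Bigr]\le K_T .
\]
{\rm(b)} There is $g_0=g_0(\rho,L)>0$ such that the stationary measures $\mu_N$
are tame for $g\le g_0$ and all $b$.
\end{prop}

\begin{proof}
(a) Take $\chi=\bar\zeta$. Lemma \ref{repl}(a), \eqref{basic} and \eqref{ibp}
give $\cS\le C(1+\cH)^{1/2}\cD^{1/2}+C(1+\cH)$. We conclude by \eqref{ent},
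\eqref{PD} and Gronwall's lemma. This also bounds $\int_0^T\cP_{1/2}$.

(b) Take $F=0$ and $\vartheta_*=b(1-x_3/\delta)_+$. We apply Lemma
\ref{repl}(b) to $w_1$ and Lemma \ref{repl}(a) to $w_2$, and get
\[
\cS\le C_1(b\delta^{1/3}+g)(\cH+\cD)+C_{\delta,b}(1+\cD^{1/2}),
\qquad C_1=C_1(\rho,L).
\]
Choose $g_0$ small in terms of $C_0$ and $C_1$, and then $\delta$ small in
terms of $b$. By Lemma \ref{lsi}(a), \eqref{ent} and \eqref{PD},
\[
\frac d{dt}\hat\cH\le-c\hat\cH+C+2I_t/N .
\]
Given $\mu'\le e^{o(N)}\mu_N$, let $Q$ be the stationary process on $[-N,0]$
weighted by $(d\mu'/d\mu_N)(\eta_0)$. It is admissible and $Q_0=\mu'$. Since
always $\hat\cH\le CN^2$, integration gives $\hat\cH(0)\le C/c+o(1)$.
\end{proof}

\section{The incompressible limit}

From now on $\chi=\bar\zeta$, and
$\hat X_G=X_G-\langle\bar\zeta,G\rangle$. A test function is \emph{slow} if it
has the form
\[
G=\mathrm{const}+U\cdot v+\Theta\psi,\qquad
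U,\Theta\in C_c^\infty(\Omega),\quad\dv U=0 .
\]
Let $\bS$ be the closure of the slow functions in $L^2(\Omega;\R^\Sigma)$. Fix
a countable $\mathbb Q$-linear space $\mathcal T$ of smooth functions. We
require it to contain $L^2$-dense subsets of the slow functions, of
$C_c^\infty(\Omega;\cI)$ and of $\bS^\perp$, together with any countably many
functions prescribed in advance. Both theorems will follow from the next
statement.

\begin{prop}\label{main}
Let the initial laws be tame and let $V_N$ be visible events. Along a
subsequence, there are visible events $V_N'\subset V_N$, a constant $\mathsf m$
and a Leray--Hopf solution $(u,\theta)$ on $[0,T]$, with the additional force
$Fe_3$, with the following property. Put $\zeta=\zeta[u,\theta]+\mathsf m$. For
every $G\in\mathcal T$, uniformly on $V_N'$,
\[
X_G(\eta_\cdot)\to\langle\zeta(\cdot),G\rangle\quad\text{in }L^2(0,T).
\]
The convergence is uniform in $t$ if $G\in\mathcal T\cap\bS$.
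\end{prop}

We need two more lemmas, also proved in Section 6. The first defines the
transport coefficients. Let $\cl=\cl_{ex}+\cl_{col}$, acting on local functions
on $\Z^3\times\Sigma$. Let $\mathcal X$ be the set of finite nonempty subsets
of $\Z^3\times\Sigma$, modulo translations. For $\phi:\mathcal X\to\R$ let
$\phi_n$ be its restriction to sets of $n$ elements, so that
$\phi_1\in\R^\Sigma$. Consider the translation invariant formal series
$\Gamma_\phi=\sum_A\phi(A)\xi_A$, and put
\[
\ip w\phi=\nu(w\Gamma_\phi),\qquad
\|\phi\|_+^2=\frac12\sum_m\|\nabla_m\Gamma_\phi\|_\nu^2 .
\]
Here $w$ is local and $m$ runs over exchanges and collisions modulo
translations. For two local functions,
$\ip w{w'}=\sum_x\mathrm{Cov}_\nu(w,\tau_xw')$. Let $\bH$ be the space of
$\phi$ such that $\|\phi\|_+<\infty$, $\phi_1\perp\cI$, and each $\phi_n$ with
$n\ge2$ tends to zero at infinity.

\begin{lem}\label{cell}
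{\rm(a)} Let $\|\phi\|_+<\infty$ and fix the channels of $n\ge2$ elements. Then
$\phi(A)$ has a limit as the diameter of $A$ tends to infinity.

\noindent{\rm(b)} For every $w\in\cG$ there is a unique $\phi^w\in\bH$ such
that $-\ip{\cl\varphi}{\phi^w}=\ip\varphi w$ for all local $\varphi$. It
satisfies $\|\phi^w\|_+^2=\ip w{\phi^w}$.
\end{lem}

Let $\mathbb P$ be the space of arrays
$P_i=\sum_jU_{ij}v_j+\Theta_i\psi$, $i=1,2,3$, with $\operatorname{tr}U=0$.
Gradients of slow functions take values in $\mathbb P$. By \eqref{moments} and
\eqref{means}, $W(P)\in\cG$ for $P\in\mathbb P$. The Green--Kubo form is
\begin{equation}\label{GK}
\cB(P,P')=h\sum_{i,\sigma}P_{i,\sigma}P'_{i,\sigma}+\ip{W(P)}{\phi^{W(P')}},
\qquad P,P'\in\mathbb P .
\end{equation}
By Lemma \ref{cell}, $\cB(P,P)\ge h|P|^2$, and $\cB$ is invariant under the
symmetries of the cube. It therefore has the form
\[
\cB=300h\sum_{i,j}\bigl(DU_{ij}U'_{ij}+D'\delta_{ij}U_{ii}U'_{ii}
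+D''U_{ij}U'_{ji}\bigr)+200h\kappa\,\Theta\cdot\Theta' .
\]
This defines $D,D',\kappa$. The term in $D''$ integrates to zero on
divergence-free fields in $H_0^1$.

\begin{lem}\label{temp}
Let $u,\theta\in L^\infty(0,T;L^2)\cap L^2(0,T;H_0^1)$, with $\dv u=0$, solve
the temperature equation in \eqref{OB}. Then, for almost all $s<t$,
\[
\Bigl[\tfrac12\int\theta\,\cM\theta\Bigr]_s^t+\kappa\int_s^t\|\nabla\theta\|^2
=kb\int_s^t\!\!\int_\Omega u_3\theta .
\]
\end{lem}

\noindent{\bf Proof of Proposition \ref{main}.}
We pass to subsequences without further mention. Countably many negligible
sequences can be removed from a visible one, the $n$-th for $N\ge N(n)$, so
that what remains is visible.

\smallskip\noindent\emph{Step 1: the currents.}
Let $G\in C_c^\infty(\Omega;\cI)$ have velocity component $U$. The current
along a bond is $\eta_x-\eta_y+\frac{v_i}2(\eta_x-\eta_y)^2$. Summation by parts
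and Taylor's formula give
\begin{equation}\label{LX}
h\,\cl_NX_G=\sum_x\tau_x\Bigl[\frac1NW(\nabla G)
-\frac2{N^2}\Bigl(g-\frac{150F}{hN}\Bigr)U_3\gamma\Bigr]
+hX_{\Delta G}+\mathcal E_N .
\end{equation}
The coefficients of degree one in the current are centred differences of $G$,
hence correct up to $O(N^{-2})$. Those of degree two are correct up to
$O(N^{-1})$. By \eqref{basic} and Lemma \ref{repl}(a),
$|E_f\mathcal E_N|\le CN^{-1}(1+\cH+\cD)$ for every $f$.

\smallskip\noindent\emph{Step 2: compactness of the slow modes.}
We claim that, for suitable $K$ and $K_G$ and every $\delta>0$, the events
\begin{equation}\label{tight}
\sup_t|\hat X_G|>K\|G\|,\qquad
\sup_{|t-s|\le\delta}|X_G(\eta_t)-X_G(\eta_s)|>K_G\sqrt\delta
\end{equation}
are negligible. In the first $G\ne0$ is smooth, and in the second $G$ is slow.

Take a time grid of mesh $N^{-6}$. Outside a negligible event, each interval of
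the grid contains at most $N$ jumps, and these change $X_G$ by $O(N^{-1})$. The
grid has polynomial size. If the claim failed, the corresponding inequality
would therefore hold on a visible event, up to $o(1)$, at deterministic times
and with a deterministic sign. Condition on this event. In the first case we
contradict \eqref{basic} and Proposition \ref{apriori}(a). In the second case
$W(\nabla G)\in\cG$ and $\int U_3=0$, so \eqref{LX} and Lemma \ref{repl}(a)
give $|E_{f_t}\cl_NX_G|\le C_G(1+\cD^{1/2})+o(1)\cD$. With \eqref{mean} this
again is a contradiction, for $K_G$ large.

\smallskip\noindent\emph{Step 3: absence of sound waves.}
We claim that $\{\int_0^T\hat X_{G_0}^2dt>\delta\}$ is negligible for
$G_0\in\mathcal T\cap\bS^\perp$. Suppose that it is visible. Remove from it the
first events in \eqref{tight}, for $G\in\mathcal T$, and condition on what
remains. The density $f_*=T^{-1}\int_0^Tf_t\,dt$ has bounded $\cH+\cD$. By
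\eqref{basic}, the formula
\[
\langle\sC G,G'\rangle=\lim E_{f_*}\hat X_G\hat X_{G'}
\]
defines a bounded symmetric operator on $L^2$. We show that $\sC G_0=0$, which
is a contradiction.

For $G\in\mathcal T$ let $\Phi$ be $\hat X_G/(K\|G\|)$ truncated to $[-1,1]$.
The truncation has no effect on the support of $f_*$. Since
$N\sum_m\sup|\nabla_m\Phi|^2\le C+o(1)$, the density $f'\propto(2+\Phi)f_*$
satisfies $\limsup(\cH+\cD)\le C$, uniformly in $G$. For any $Z$,
\begin{equation}\label{weight}
E_{f_*}[\Phi Z]=(2+E_{f_*}\Phi)E_{f'}Z-2E_{f_*}Z .
\end{equation}
Take $Z=\hat X_{G'}$ and apply Lemma \ref{prof} to $f'$ and $f_*$. It follows
that $\sC$ maps $L^2$ boundedly into $\bK$. In particular $\sC$ is compact.

Let $\Pi$ be the orthogonal projection of $\R^\Sigma$ on $\cI$, and let
$\sE G=\Pi(v\cdot\nabla G)$. This operator is antisymmetric on $\bK$. For
$G\in C_c^\infty(\Omega;\cI)$, formula \eqref{LX} reads
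\[
N^{-1}\cl_NX_G=(1-2\rho)\hat X_{\sE G}+Z_N .
\]
The constant part of the force has been cancelled by the gradient of
$\bar\pi$. By Lemma \ref{repl}(a), $E_fZ_N\to0$ whenever $\cH+\cD$ is bounded.
Apply \eqref{mean} to $\hat X_G\hat X_{G'}$, for such $G,G'$ in $\mathcal T$,
and divide by $N$. The carr\'e du champ is $O(N^{-1})$, and \eqref{weight}
disposes of the terms containing $Z_N$. We get
$\langle\sC\sE G,G'\rangle+\langle\sC G,\sE G'\rangle=0$. After integration by
parts, this says that the bounded operator $\sE\sC$ is antisymmetric on
$L^2(\Omega;\cI)$. Hence $\sE\sC=\sC\sE$ on $\bK$.

An eigenspace of $\sC$ with nonzero eigenvalue is thus a finite-dimensional
subspace of $\bK$, invariant under $\sE$. Its complexification is spanned by
solutions of $\sE\zeta=i\omega\zeta$ with $\omega$ real. By \eqref{moments}, if
$\omega\ne0$ this equation reads
\[
\nabla\pi=i\omega u,\qquad 5\vartheta=3\pi,\qquad 5\dv u=9i\omega\pi .
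\]
So $\Delta\pi=-\frac95\omega^2\pi$, while both $\pi$ and $\partial_3\pi$ vanish
on the walls. Each horizontal Fourier coefficient of $\pi$ solves a second
order equation with zero Cauchy data, and $\zeta=0$. Therefore $\omega=0$,
which means $\nabla\pi=0$ and $\dv u=0$. The range of $\sC$ lies in $\bS$, and
$\sC G_0=0$.

\smallskip\noindent\emph{Step 4: the state to second order.}
Remove from $V_N$ the negligible events of Steps 2 and 3. By the
Arzel\`a--Ascoli theorem, finitely many slow coordinates can then be located,
to any fixed precision, in one of a bounded number of ways. The pigeonhole
principle and a diagonal argument give visible events $V_N'$ on which the
convergence in the proposition holds. The limit is a deterministic field
$\zeta$, and $\hat\zeta=\zeta-\bar\zeta$ is weakly continuous with values in
$\bS$. Let $Q^N=P^N(\cdot\,|V_N')$. By Lemma \ref{prof},
$\hat\zeta\in L^2(0,T;\bK)$. By conservation of mass,
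$\zeta=\zeta[u,\theta]+\mathsf m$, with $u,\theta\in L^2(0,T;H_0^1)$ and
$\dv u=0$. By \eqref{basic}, $X_G\to\langle\zeta,G\rangle$ in
$L^2(Q^N\times dt)$ for every Riemann integrable $G$.

For $w\in\cG$, Lemma \ref{repl}(a) bounds $w^N$ in $L^2_tL^1_x$ and in
$L^1_tL^{3/2}_x$, hence in $L^{5/4}_{t,x}$. Let $[w]$ be its weak limit. It
follows that $NE_{f_t}\tau_xw$ converges weakly to $\tilde w'(\zeta)$ for
every local $w$ of mean zero. For $|A|\ge2$, $[\xi_A]$ is invariant under
translations of $A$. We define $\phi=\phi(t,x)$, with $\phi_1\perp\cI$, by
requiring
\[
\ip w\phi=[w]-\tfrac12\tilde w''(\zeta,\zeta)
\]
for $w=\xi_A$, $|A|\ge2$, and for $w=\lambda\cdot\xi_0$, $\lambda\perp\cI$.
Since $[\xi_{y,\sigma}-\xi_{0,\sigma}]=\sqrt h\,y\cdot\nabla\zeta_\sigma$, we
have for all $w\in\cG$
\begin{equation}\label{local}
[w]=\tfrac12\tilde w''(\zeta,\zeta)+\nu(w\Gamma),\qquad
\Gamma=\sum_{y,\sigma}(y\cdot\nabla\zeta_\sigma)(\eta_{y,\sigma}-\rho)
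+\Gamma_\phi .
\end{equation}

Next let $\ell'$ be of order $\delta N$. Each of the averages in
$\tau_xY^A_{\ell'}$, multiplied by $N$, converges in $L^2(Q^N\times dt)$ to an
average of $\sqrt h\,\zeta_\sigma$. The averages themselves are bounded. So, as
$N\to\infty$ and then $\delta\to0$, $(Y^A_{\ell'})^N$ converges in $L^1_{t,x}$
to $h\zeta_\sigma\zeta_{\sigma'}$ if $A$ has two elements, with channels
$\sigma,\sigma'$, and to $0$ if $|A|\ge3$. In both cases the limit is
$\frac12\tilde\xi_A''(\zeta,\zeta)$. Lemma \ref{repl}(c) now gives
\begin{equation}\label{infinity}
\|\ip{Y_\ell^A}\phi\|_{L^1_{t,x}}\le C\ell^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 5: the entropy production.}
We show that, for $s<t$,
\begin{equation}\label{prod}
\liminf_N\int_s^t\cP_\ve\ge(1-\ve)\int_s^t\!\!\int_\Omega
\bigl(h|\nabla\hat\zeta|^2+\|\phi\|_+^2+2gh^2u_3^2\bigr).
\end{equation}
The inequality between arithmetic and geometric means gives
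$a^{1-\ve}a'^{\,\ve}\le(1-\ve)ae^{\ve y}+\ve a'e^{-(1-\ve)y}$. Thus, for
$|y|\le1$,
\[
\Psi_\ve(a,a')\ge(1-\ve)\bigl[y(a'-a)-\tfrac12y^2(\ve a+(1-\ve)a')\bigr]
-C|y|^3(a+a').
\]
Fix an exchange or collision $m$. Let $Y(t,x)$ be a finite combination, with
coefficients in $C_c^\infty((s,t)\times\Omega)$, of local functions that change
sign under $m$. Such local functions have vanishing equilibrium averages, and
so belong to $\cG$. For the translate of $m$ by $x$, take
$y=N^{-2}\tau_xY(t,x/N)$. If $r$ denotes the rate of this move divided by
$N^2$, then $r+r\circ m=2$ where the move acts, and
\[
\sum_\eta\hat\nu\,r\,y\,\nabla_m\hat f
=-E_{f_t}\Bigl[y\Bigl(r+(r\circ m)\frac{\hat\nu\circ m}{\hat\nu}\Bigr)\Bigr].
\]
Let $\bar\Gamma$ be the linear part of $\Gamma$ in \eqref{local}, with
$\bar\zeta$ in place of $\zeta$. Then
$\hat\nu\circ m/\hat\nu=1+N^{-2}\nabla_m\bar\Gamma+O(N^{-4})$. By
\eqref{local} and \eqref{basic}, the translates of $m$ contribute to the left
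side of \eqref{prod} at least
\[
(1-\ve)\iint\Bigl[\nu\bigl(Y\nabla_m(\Gamma-\bar\Gamma)\bigr)
-\tfrac12\nu(Y^2)\Bigr].
\]
The supremum over $Y$ of the integral is
$\frac12\iint\|\nabla_m(\Gamma-\bar\Gamma)\|_\nu^2$. For an exchange,
$\nabla_m\Gamma_\phi$ has no part of degree one, and collisions do not act on
the linear part of $\Gamma-\bar\Gamma$. The sum over $m$ therefore gives the
first two terms of \eqref{prod}. For the jumps due to gravity take
$y=N^{-1}Y(t,x/N)$ with scalar $Y$. By \eqref{means} they contribute
$(1-\ve)gh^2\iint(-2u_3Y-\frac12Y^2)$, and optimizing gives the third term.

In particular $\|\phi\|_+<\infty$ almost everywhere. By \eqref{infinity} the
limits in Lemma \ref{cell}(a) vanish. So $\phi(t,x)\in\bH$ almost everywhere.

\smallskip\noindent\emph{Step 6: the equations.}
Let $\varphi$ be local, and apply \eqref{mean} to
$N^{-3}\sum_xG(x/N)\tau_x\varphi$, with scalar $G\in C_c^\infty(\Omega)$. By
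\eqref{basic} its expectation converges to a constant. Moreover
$\widetilde{\cl\varphi}=0$, since the measures $\nu_\lambda$, $\lambda\in\cI$,
are invariant for $\cl$. Hence
\[
\nu(\Gamma\,\cl\varphi)+g\ip\varphi{\gamma^*-\gamma}=0 .
\]
The adjoint of $\cl$ has the opposite drifts, so the linear part of $\Gamma$
contributes $-\ip\varphi{W(\nabla\zeta)}$ to the first term. Put
$\bar w=-bw_1+gw_2=g(\gamma^*-\gamma)-W(\nabla\bar\zeta)$. We have found
\[
-\ip{\cl\varphi}\phi=\ip\varphi{\bar w-W(\nabla\hat\zeta)} .
\]
Since $\nabla\hat\zeta\in\mathbb P$, Lemma \ref{cell}(b) gives
\begin{equation}\label{phi}
\phi=\phi^{\bar w}-\phi^{W(\nabla\hat\zeta)},\qquad
\|\phi\|_+^2=\ip{\bar w-W(\nabla\hat\zeta)}\phi .
\end{equation}

Now let $G=U\cdot v+\Theta\psi$ be slow, and pass to the limit in \eqref{mean}
and \eqref{LX}. The function $\phi^{\bar w}$ does not depend on $x$ and drops
out. We get
\[
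h\frac d{dt}\langle\zeta,G\rangle=\int_\Omega\Bigl[
\frac{h''}2\sum_\sigma(v\cdot\nabla G_\sigma)\zeta_\sigma^2
-\cB(\nabla G,\nabla\hat\zeta)
+\bigl(300hF-2g\tilde\gamma'(\zeta)\bigr)U_3\Bigr].
\]
Write $\vartheta=b(1-x_3)+\theta$. By \eqref{moments}, the first term is
\[
300hk\,u\otimes u:\nabla U+200hk\,\vartheta\,u\cdot\nabla\Theta .
\]
Functions of $(t,x_3)$ integrate to zero against $U_3$. So, by \eqref{means},
$-2g\tilde\gamma'(\zeta)$ can be replaced by $300h\beta g\theta$. Finally,
$\langle\zeta,G\rangle=300\int u\cdot U+200\int\Theta\,\cM\theta$ plus a
constant. This is the weak form of \eqref{OB}.

\smallskip\noindent\emph{Step 7: the energy inequality.}
In Lemma \ref{lsi}(b), the variables $N(\rho_{B,\sigma}-\rho)$ converge in
$L^2(Q^N\times dt)$, so their squares are uniformly integrable. The third term
there is thus $o(1)$ after integration in time. Letting $\delta\to0$, we find
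$\limsup\int\cH\,dt\le\frac h2\int\|\zeta\|^2dt$. Conversely, the entropy
inequality gives $\cH\ge hE_{f_t}X_G-\frac h2\|G\|^2-o(1)$, so that
$\liminf\cH\ge\frac h2\|\zeta\|^2$ for almost every $t$. Along a subsequence,
therefore, $\cH\to\frac h2\|\zeta\|^2$ for almost every $t$. Equivalently,
\[
\hat\cH\to\frac h2\|\hat\zeta\|^2
=\frac h2\Bigl(300\|u\|^2+200\int\theta\,\cM\theta\Bigr)+\mathrm{const}.
\]

We pass to the limit in \eqref{source}. Since $\int_\Omega\nabla\hat\zeta=0$,
the last two sums in the bracket cancel in the limit. By \eqref{local} and
\eqref{means}, $\cS$ converges weakly in time to
\[
\int_\Omega\Bigl[\ip{\bar w}\phi+2gh^2u_3^2
+h\bigl((300\beta g+200kb)\theta+300F\bigr)u_3\Bigr].
\]
By \eqref{phi}, and again because $\int_\Omega\nabla\hat\zeta=0$,
\[
\int_\Omega\bigl(h|\nabla\hat\zeta|^2+\|\phi\|_+^2-\ip{\bar w}\phi\bigr)
=\int_\Omega\cB(\nabla\hat\zeta,\nabla\hat\zeta).
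\]
Insert this and \eqref{prod} in \eqref{ent}, and let $N\to\infty$ and then
$\ve\to0$. For almost all $s<t$,
\begin{equation}\label{total}
\begin{split}
\Bigl[150\|u\|^2+100\int\theta\,\cM\theta\Bigr]_s^t
&+\int_s^t\bigl(300\,\mathfrak a(u)+200\kappa\|\nabla\theta\|^2\bigr)\\
&\le\int_s^t\!\!\int_\Omega\bigl((300\beta g+200kb)\theta+300F\bigr)u_3 .
\end{split}
\end{equation}
Subtracting the identity of Lemma \ref{temp} gives \eqref{LH}. It extends to
all $t$ by weak continuity. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{th1}.}
If the exceptional event were not negligible, we could apply Proposition
\ref{main} to a visible subsequence of it. Put $\zeta_0=\zeta[u_0,\theta_0]$.
Under the conditioned law, $H(Q_0|\nu_{\zeta_0/N})=o(N)$. Since
$\zeta_0-\bar\zeta\in\bS$, this implies $\zeta(0)=\zeta_0$, $\mathsf m=0$ and
$\hat\cH(0)\to\frac h2\|\zeta_0-\bar\zeta\|^2$. So \eqref{total} holds with
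$s=0$. Together with weak continuity, it shows that the solution converges
strongly to its data as $t\to0$, outside a null set of times. Hence Lemma
\ref{temp} and \eqref{LH} also hold with $s=0$. The limit is a Leray--Hopf
solution with data $(u_0,\theta_0)$, which contradicts the definition of the
exceptional event. \qed

\section{The stationary measure}

We first describe the solutions of \eqref{OB} near the threshold; see \cite{MW}
for the bifurcation theory of the classical system. In the variables
$z=(u,\tilde\theta)$ the equations depend on $g$ and $b$ only through $R$.
Write $z=a+y$, with $a\in\cN$ and $y\perp\cN$. Fix a unit vector
$(U,\Theta)\in\cN$; necessarily $U_3\not\equiv0$. Fix also a nonnegative
$\omega\in C_c^\infty(0,1)$ with integral one, and put
$F_\delta=\delta\,\omega(t)U_3(x)$.

\begin{lem}\label{pde}
If $R\le R_c$, the only entire solution is $0$. There are
$\ve_0,c,c_1,C>0$ such that, if $\ve=R-R_c\in(0,\ve_0)$ and
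$a_*=c_1\sqrt\ve$, the following holds.

\noindent{\rm(a)} Every entire solution satisfies $|z|\le C\sqrt\ve$ and
$|y|\le C\sqrt\ve\,|a|$. Moreover $\frac d{dt}|a|\ge c\ve|a|$ whenever
$0<|a|\le2a_*$.

\noindent{\rm(b)} For $0<\delta\le\ve$ there is an integer $T$ such that every
Leray--Hopf solution on $[-1,T]$ with the force $F_\delta e_3$, vanishing on
$[-1,0]$, has $|a(T)|>a_*$.
\end{lem}

\begin{proof}
Differential inequalities are meant in integrated form, from almost every
initial time. We have $\mathfrak q(z)=\mathfrak q(y)\ge c|y|^2$. By \eqref{LH}
and Lemma \ref{temp},
\begin{equation}\label{z}
\frac12\frac d{dt}|z|^2\le-\mathfrak q(y)+2\ve\int u_3\tilde\theta+\int Fu_3 .
\end{equation}
For $R<R_c$ and $F=0$ the right side is at most $-c|z|^2$, and entire solutions
vanish. On $\cN$ the form $\mathfrak b(z)=2\int u_3\tilde\theta$ is comparable
to $|z|^2$. Test the equations with elements of $\cN$, and use
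$\int(u\cdot\nabla a)\cdot a=0$. For $F=0$ and $\ve\ge0$ this gives
\begin{equation}\label{a}
\Bigl|\frac12\frac d{dt}|a|^2-\ve\,\mathfrak b(a)\Bigr|
\le C(\ve+|z|)\,|a|\,|y| .
\end{equation}

Choose $\varphi\in C_c^\infty(0,1)$ with $\varphi'=1$ on $[\delta',1-\delta']$
and $|\varphi'|\le C/\delta'$. Elements of $\cN$ are smooth and vanish on the
walls. For small $\delta'$ we thus have
$\int\varphi'(x_3)u_3\tilde\theta\ge c|z|^2$ on $\cN$. Since $a$ has zero
horizontal mean,
\[
\frac d{dt}\int\varphi\,\cM\tilde\theta
=k\int\varphi'u_3\tilde\theta+\kappa\int\varphi''\tilde\theta
\ge c|a|^2-C|y|^2-C|y| .
\]
Put $\mathcal F=\frac12|z|^2-K\ve\int\varphi\,\cM\tilde\theta$. For $K$ large
and then $\ve$ small, \eqref{z} with $F=0$ gives
\[
\dot{\mathcal F}\le-\ve|z|^2+C\ve^2\le-\ve\mathcal F+C\ve^2 .
\]
Hence $|z|^2\le C\ve$ for entire solutions, and also for all later times if
$|z|^2\le\ve$ initially. When $R=R_c$, the same computation applies with any
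small $\ve>0$ in the definition of $\mathcal F$. Entire solutions then vanish.

Suppose $|z|^2\le C\ve$ and $F=0$. From \eqref{z} and \eqref{a},
\[
\frac d{dt}|y|^2\le-c|y|^2+C\ve|a|^2,\qquad
\Bigl|\frac d{dt}|a|^2\Bigr|\le C(\ve|a|^2+|y|^2).
\]
For $K'$ large and $\ve$ small, $Y=|y|^2-K'\ve|a|^2$ therefore satisfies
$\dot Y\le-\frac c2Y$. For entire solutions this forces $Y\le0$. Inserting this
bound in \eqref{a} proves (a), if $c_1$ is small.

For (b), \eqref{z} gives $|z|\le C\delta$ on $[0,1]$. Testing with $(U,\Theta)$,
\[
|a(1)|\ge\delta\|U_3\|^2-C\ve\delta-C\delta^2\ge c\delta .
\]
For $t\ge1$, the inequality for $Y$ gives
$|y|\le C\sqrt\ve|a|+C\delta e^{-c(t-1)}$. By \eqref{a}, whenever
$0<|a|\le2a_*$,
\[
\frac d{dt}|a|\ge c\ve|a|-C\sqrt\ve\,\delta\,e^{-c(t-1)} .
\]
The integral of the last term is $O(\sqrt\ve\,\delta)$, which is small compared
with $|a(1)|$ and with $a_*$. So $|a|$ grows exponentially until it reaches
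$2a_*$, and it stays above $a_*$ afterwards.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th2}.}
Let $P^N$ be the law of the stationary process, with $t\in\R$. By Proposition
\ref{apriori}(b), we can apply Proposition \ref{main} on $[-n,n]$ for every $n$
and take a diagonal sequence. We obtain the following statement.

\begin{quote}
$(*)$ Every visible sequence of events contains, along a subsequence, visible
events on which the trajectory converges to an entire solution.
\end{quote}
The limit is bounded in $L^2$ because the conditioned marginals are bounded by
$e^{o(N)}\mu_N$ at every time. Also $\mathsf m=0$, by the choice of $M_N$.

If (1) failed, then by stationarity, with probability bounded below along a
subsequence, the distance in (1) would exceed some $\delta>0$ during a fraction
$\delta$ of the time interval $[0,1]$. This contradicts $(*)$. Part (2) follows
from (1) and Lemma \ref{pde}.

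We prove (3). The functions $G^j$ belong to $\bS$, so in $(*)$ the order
parameter converges locally uniformly in time. The upper bound on $|a^N|$, and
the assertion on $\mathbb A$, follow from $(*)$ and Lemma \ref{pde}(a). The
same lemma shows that no entire solution has $|a(0)|\ge a_*\ge|a(1)|$. Hence
the event $\{|a^N(0)|\ge a_*>|a^N(1)|\}$ is negligible. By stationarity, the
event $\{|a^N(0)|<a_*\le|a^N(1)|\}$ has the same probability. There is thus
$c_2>0$ such that, for large $N$ and every integer $T\ge1$,
\begin{equation}\label{flux}
P^N\bigl(|a^N(0)|<a_*\le|a^N(T)|\bigr)\le Te^{-c_2N}.
\end{equation}

Suppose that $\{|a^N(0)|<a_*\}$ is not negligible. Then $(*)$ gives an entire
solution with $|a(0)|\le a_*$. By Lemma \ref{pde}(a), this solution tends to
zero as $t\to-\infty$. Shifting time and taking a diagonal sequence, we find
visible events $V_N$, determined by the trajectory on $[-1,0]$, on which
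$\int_{-1}^0\hat X_G^2dt\to0$ for all $G\in\mathcal T$.

Let $Q^N$ be the law of the process started from $\mu_N$ at time $-1$, with
gravity modulated by $F_\delta$, and conditioned on $V_N$. The modulation acts
only after time $0$, so $V_N$ is visible for the modulated process too. By
Proposition \ref{main} and Lemma \ref{pde}(b), the event in \eqref{flux} has
$Q^N$-probability tending to one, for a suitable $T=T(\delta)$. The modulation
changes $O(N^3)$ bounded rates by a factor $1+O(\delta/N)$ during a unit time.
Therefore
\[
H(Q^N|P^N)\le C\delta^2N+o(N).
\]
By the entropy inequality, the left side of \eqref{flux} is at least
$e^{-2C\delta^2N-o(N)}$. For small $\delta$ this contradicts \eqref{flux}. So
$\{|a^N(0)|<a_*\}$ is negligible, which is the lower bound in (3). \qed

\section{Estimates on bulk and boundary terms}

\noindent{\bf Proof of Lemma \ref{repl}.}
We begin by smoothing $f$. Let $f^{(t)}$ be the density obtained by resampling
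each slot from $\nu$ at rate one for a time $t$, and put $q=\sqrt{f^{(1)}}$.
Since $E_{q^2}\xi_A=e^{-|A|}E_f\xi_A$, homogeneous polynomials can be estimated
under $q^2$ instead of $f$. Let $E_s$ denote integration over $\eta_s$, and let
$\partial_s\Phi=E_s(\xi_s\Phi)$. Define
\[
\alpha(x)=N\sum_\sigma\|\partial_{x,\sigma}q\|_\nu,\qquad
d(x)=N^2\sum_m\|\nabla_m\sqrt f\|_\nu ,
\]
where $m$ runs over the exchanges and collisions involving $x$. We claim that
\begin{equation}\label{alpha}
\|d\|_2^2\le C\cD,\qquad\|\alpha\|_2^2\le C\cH,\qquad
\|\alpha\|_6^2\le C(\cH+\cD).
\end{equation}
The first bound is clear. The entropy of $f^{(t)}$ decreases at a rate at least
$4\sum_s\|\partial_s\sqrt{f^{(t)}}\|_\nu^2$. By convexity each term of this sum
is nonincreasing in $t$, and the second bound follows. If the exchange $m$
swaps $s$ and $s'$, then
$\|\partial_{s'}q\|_\nu=\|\partial_s(q\circ m)\|_\nu$. Resampling commutes with
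$m$, so by convexity
\[
\bigl|\|\partial_sq\|_\nu-\|\partial_{s'}q\|_\nu\bigr|
\le\|\nabla_mq\|_\nu\le\|\nabla_m\sqrt f\|_\nu .
\]
Thus $N|\alpha(x)-\alpha(y)|\le d(x)$ for neighbouring sites. The discrete
Sobolev inequality gives the third bound.

We have $\xi_sq=\partial_s^*q+\xi_s^2\partial_sq$, and $\partial_s$ commutes
with $\partial^*_{s'}$ for $s\ne s'$. For any real coefficients $\lambda_s$,
this yields
\[
\Bigl\|\sum\lambda_s\xi_s\,q\Bigr\|_\nu
\le\Bigl(\sum\lambda_s^2\Bigr)^{1/2}+C\sum|\lambda_s|\,\|\partial_sq\|_\nu .
\]
Let $\alpha_\ell(x)$ and $d_\ell(x)$ be $\ell^{-3}$ times the sums of $\alpha$
and $d$ over the sites within distance $C\ell$ of $x$, with $C$ large enough.
Each factor $Z$ of $\tau_xY^A_\ell$ or $\tau_xY^A_{2\ell}$ is bounded and
satisfies
\begin{equation}\label{factor}
\|Zq\|_\nu\le C\bigl(\ell^{-3/2}+N^{-1}\alpha_\ell(x)\bigr).
\end{equation}

We pass from $\tau_xY^A_\ell$ to $\tau_xY^A_{2\ell}$ one factor at a time. The
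change in the $j$-th factor can be written as
$\sum c_{ss'}(\xi_s-\xi_{s'})$ with $|c_{ss'}|\le C\ell^{-2}$, by moving the
mass of one cube to the other, one coordinate at a time. The sum runs over
$O(\ell^3)$ bonds whose first coordinate, relative to $x$, lies in
$[4^j\ell,4^{j+1}\ell)$. The other factors do not depend on these slots, and
there is at least one of them. By \eqref{ibp} and \eqref{factor},
\begin{equation}\label{step}
N^2|E_f\tau_x(Y^A_\ell-Y^A_{2\ell})|\le C\varrho_\ell(x),\qquad
\varrho_\ell=\bigl(\ell^{-1/2}+\ell N^{-1}\alpha_\ell\bigr)d_\ell .
\end{equation}
Summing over $\ell$ and using \eqref{alpha} proves (c).

A bounded number of exchanges turns $\xi_A$ into $Y_1^A$, at a cost $Cd_1$. At
the last scale $\ell$, of order $\delta_0N$, \eqref{factor} gives
$N^2|E_f\tau_xY^A_\ell|\le C(1+\alpha_\ell^2)$. H\"older's inequality and
\eqref{alpha} now prove (a) for $w=\xi_A$, $|A|\ge2$.

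Let $w\in\cG$ be general. Its part of degree one can be moved to the origin by
exchanges, where it becomes $\lambda\cdot\xi_0$ with $\lambda\perp\cI$. The
compression of $\cl_{col}$ to the functions $\lambda'\cdot\xi_0$ is symmetric
with kernel $\cI$. So $\lambda\cdot\xi_0$ equals
$\cl_{col}(\lambda'\cdot\xi_0)$ plus terms of degree at least two, for some
$\lambda'$. Thus $w$ is a polynomial with terms of degree at least two, plus
finitely many terms $\nabla_m\varphi$ with $\varphi$ local. The latter cost
$Cd_1$ by \eqref{ibp}, and (a) follows.

For (b), take the odd part of this decomposition. It suffices to treat
$w=\xi_A-\xi_{\bar A}$, where $\bar A$ is $A$ with all channels reversed. Let
$x_3\le\delta N$ and $\delta N\le\ell'<2\delta N$. We apply \eqref{step} to $A$
and to $\bar A$, up to the scale $\ell'$. We then turn $\tau_xY^A_{\ell'}$ into
$\tau_xY^{\bar A}_{\ell'}$, one factor at a time. For this we move the mass of
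each cube vertically down in its channel $\sigma$, across the exchange
$\sigma\leftrightarrow\bar\sigma$ at the wall, and up again in $\bar\sigma$.
These flows lie in disjoint columns and obey the same bounds as before. Hence
$|w^N(x)|\le C\sum_{\ell\le\ell'}\varrho_\ell(x)$, with no final term. By
H\"older's inequality the $L^1$ norm of this sum on the layer is at most
$C\delta^{1/2}\|d\|_2+C\delta^{4/3}\|\alpha\|_6\|d\|_2$. This proves (b). \qed

\medskip
\noindent{\bf Proof of Lemma \ref{prof}.}
Let $\zeta^N$ be the profile. It is bounded in $L^2$ by \eqref{basic}, and its
gradient is bounded in $L^2$ by \eqref{ibp}. Lemma \ref{repl}(a), applied to
$\lambda\cdot\xi_0$ with $\lambda\perp\cI$, shows that its limit points take
values in $\cI$. Let $m$ be the wall move that swaps $s=(x,\sigma)$ and
$s'=(x,\sigma')$. By \eqref{ibp}, applied to $r_mf$,
\[
|E_f[r_m(\eta_s-\eta_{s'})]|\le C\|\nabla_m\sqrt{r_mf}\|_\nu .
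\]
On the other hand, for a local $w$ of mean zero,
\[
r_m(\eta_s-\eta_{s'})=\eta_s-\eta_{s'}
-N^{-1}h\vartheta_w(\psi(\sigma)-\psi(\sigma'))+N^{-1}\tau_xw+O(N^{-2}).
\]
With \eqref{basic}, this gives
\[
N^{-2}\sum_{x\in\text{walls}}\bigl|\zeta^N_\sigma-\zeta^N_{\sigma'}
-\vartheta_w(\psi(\sigma)-\psi(\sigma'))\bigr|^2\le CN^{-1}(1+\cH+\cD).
\]
So the trace of $\zeta-\vartheta_w\psi$ does not depend on the channel, for any
limit point $\zeta$. This means $u=0$ and $\vartheta=\vartheta_w$ on the walls.
The time-dependent statement follows by integrating these bounds. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{lsi}.}
We use the following result of Lee and Yau \cite{LeY}. Let $\mu$ be the uniform
measure on the configurations of $n$ slots with a fixed number of particles,
and suppose that the density lies in a fixed compact subset of $(0,1)$. Then,
for every probability density $f$,
\[
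\mu(f\log f)\le\frac Cn\sum_{s,s'}\mu\bigl((\nabla_{ss'}\sqrt f)^2\bigr),
\]
where the sum runs over all transpositions. In addition, the $L^2$ norm of
$\nabla_{ss'}\sqrt f$ is at most twice the sum of the corresponding norms along
a path from $s$ to $s'$.

(a) Join $(x,\sigma)$ to $(x',\sigma')$ as follows. Go down to the wall, change
channel by a wall move, return to $x$, and go to $x'$ one coordinate at a time.
Each path has $O(N)$ exchanges and at most one wall move, and each move belongs
to $O(N^4)$ paths. The $\nu$-probability of having $M_N$ particles is
polynomially small. By Schwarz's inequality,
\[
N\cH\le CN^2\sum_{ex}\|\nabla_m\sqrt f\|_\nu^2
+CN\sum_{wall}\|\nabla_m\sqrt f\|_\nu^2+C\log N .
\]
Since $r_m=1+O(b/N)$, the sum over wall moves is at most $CN^{-1}\cD+C_b$.

(b) Split the entropy into that of the variables $\rho_{B,\sigma}$ and the
conditional entropy. The first part is at most the expectation of minus the
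logarithm of the $\nu$-probability of these variables. Stirling's formula then
gives the first term. If all the densities are within $\rho/2$ of $\rho$, we
use the inequality above in each box and channel, with coordinate paths, and
tensorize. This gives the second term. Otherwise the conditional entropy is at
most $CN^3$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{cell}.}
We identify a local function with the finitely supported function on
$\mathcal X$ obtained by adding its coefficients over translates. Then
$\ip\cdot\cdot$ is the scalar product of $\ell^2(\mathcal X)$, and
$-\ip{\cl\varphi}\varphi=\|\varphi\|_+^2$. Using
$\xi_s^2=1+(1-2\rho)h^{-1/2}\xi_s$, one finds that the antisymmetric part of
$\cl$ is $\cA_0+\cA_+-\cA_+^*$, with
\begin{align*}
\cA_0\phi(A)&=\frac{1-2\rho}2\sum_{s\in A}\ \sum_{e:\,s+e\notin A}
(e\cdot v)\,\phi\bigl((A\setminus s)\cup(s+e)\bigr),\\
\cA_+\phi(A)&=\sqrt h\sum_i\sum_{s,\,s+e_i\in A}
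v_i\bigl[\phi(A\setminus(s+e_i))-\phi(A\setminus s)\bigr].
\end{align*}
Here $v$ is the velocity of $s$. Moreover,
\begin{equation}\label{split}
\|\phi\|_+^2=\sum_n\mathsf e_n+\sum_{A'}\mathcal E_0\bigl(\phi(A'\cup\cdot)\bigr),
\qquad
\mathsf e_n=\frac12\sum_{|A|=n}\sum_m(\phi(mA)-\phi(A))^2 .
\end{equation}
In $\mathsf e_n$, $A$ runs over $\mathcal X$ and $m$ over all exchanges. In the
second sum $A'$ runs over the finite sets that avoid the origin. The form
$\mathcal E_0$ is the Dirichlet form of the collisions at the origin, acting on
functions of $B\subset\{0\}\times\Sigma$. It ignores $B=\emptyset$. On vectors
$\lambda$ supported on singletons, it is comparable to $|(1-\Pi)\lambda|^2$.

\smallskip\noindent\emph{Proof of} (a). With the channels fixed, $\phi_n$ is a
function of $n$ ordered positions modulo translations. So it is a function on
$\Z^{3(n-1)}$, defined wherever the slots are distinct. Extend it by its value
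at a nearest point where it is defined. Two such points at bounded distance are
joined by a bounded number of exchanges, so the extension has finite Dirichlet
energy. In dimension at least three, such a function is a constant plus a limit
in energy of finitely supported functions. By the Sobolev inequality this limit
belongs to some $\ell^p$, $p<\infty$. This proves (a). It also shows that, for
$\phi\in\bH$, each $\phi_n$ can be approximated in the norm $\mathsf e_n^{1/2}$
by finitely supported functions.

\smallskip\noindent\emph{Contacts.} Let $\mathsf n(A)$ be the number of pairs
of elements of $A$ at distance at most one. For $\phi\in\bH$ we claim that
\begin{equation}\label{contact}
\mathsf c_n:=\sum_{|A|=n}\mathsf n(A)\phi(A)^2\le Cn\,\mathsf e_n ,
\end{equation}
with $C$ independent of $n$. We may suppose $\phi_n$ finitely supported. Fix
$s_0=(0,\sigma)$, and for $s\ne s_0$ put
$\mathsf a(s)^2=\sum_{A\ni s_0,s}\phi_n(A)^2$. If $m$ swaps $s$ and $s'$, both
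different from $s_0$, the triangle inequality gives
\[
|\mathsf a(s)-\mathsf a(s')|^2\le\sum_{A\ni s_0}(\phi_n(mA)-\phi_n(A))^2 .
\]
The sum of the right side over $m$ and $\sigma$ is at most $2n\mathsf e_n$.
Since $\Z^3$ with one point removed is connected and transient,
$\mathsf a(s)^2\le Cn\mathsf e_n$ for all $s$. Summing over $\sigma$ and over
the $s$ near the origin proves \eqref{contact}. By Schwarz's inequality,
\begin{equation}\label{sector}
|\ip{\cA_+\varphi_n}{\phi_{n+1}}|
\le C\sqrt{n\,\mathsf e_n(\varphi)\,\mathsf e_{n+1}(\phi)} .
\end{equation}

\smallskip\noindent\emph{Existence.} The bound on $\mathsf a$, and the term
$A'=\emptyset$ in \eqref{split}, show that each value $\phi(A)$ is bounded by a
multiple of $\|\phi\|_+$ on $\bH$. Hence $|\ip w\phi|\le C_w\|\phi\|_+$. Solve
the equation in an exhausting sequence of finite-dimensional spaces of finitely
supported elements of $\bH$. The solutions are bounded in $\|\cdot\|_+$, and
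their components of degree $n$ are bounded in $\ell^p$. A pointwise limit
therefore belongs to $\bH$ and solves the equation. For test functions of
degree one with coefficients in $\cI$, both sides vanish.

\smallskip\noindent\emph{The energy identity.} Let $\phi\in\bH$ be any
solution. We prove $\|\phi\|_+^2=\ip w\phi$, which also gives uniqueness. Write
$(\cdot,\cdot)_+$ for the bilinear form of $\|\cdot\|_+$. The equation is
\begin{equation}\label{weak}
(\varphi,\phi)_++\ip\varphi{\cA_0\phi}-\ip{\cA_+\varphi}\phi
+\ip\varphi{\cA_+\phi}=\ip\varphi w .
\end{equation}
By \eqref{contact} and \eqref{sector}, it holds for all $\varphi\in\ell^2$ of
bounded degree.

Fix $n\ge2$. Regard $\phi_n$ as a symmetric, translation invariant function of
$n$ ordered slots, equal to zero when two slots coincide. For functions of
ordered slots that vanish at infinity, put
\[
\|\varphi\|_*^2=\|\nabla\varphi\|_{\ell^2}^2+\|(1-\Pi)\varphi\|_{\ell^2}^2 .
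\]
Here $\nabla$ is the gradient in all $n$ positions, $\Pi$ acts on the first
channel, and sums are taken modulo translations. By \eqref{split} and
\eqref{contact}, $\|\phi_n\|_*<\infty$. Conversely, by transience of $\Z^3$, the
$\ell^2$ norm of $\varphi$ on the set where two positions are within distance
one is at most $C_n\|\nabla\varphi\|_{\ell^2}$. So the restriction
$\varphi^\circ$ of a symmetric $\varphi$ to distinct slots satisfies
$\|\varphi^\circ\|_+\le C_n\|\varphi\|_*$.

Let $S_t$ be the semigroup of $n$ independent symmetric random walks, and put
$\varphi_t=(1-S_t)\phi_n$. By Fourier transform, $\varphi_t\in\ell^2$ and
$\|S_t\phi_n\|_*\to0$ as $t\to\infty$. Now $\cA_0\phi_n$ is the restriction of
$\cA_0'\phi_n$, where $\cA_0'$ is an antisymmetric first order difference
operator with constant coefficients. It commutes with $S_t$, so $\varphi_t$ is
orthogonal to $\cA_0'\phi_n\in\ell^2$. Where two slots coincide,
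$\varphi_t=-S_t\phi_n$, and this tends to zero in $\ell^2$ of that set. Hence
\[
\ip{\varphi_t^\circ}{\cA_0\phi_n}\to0,\qquad
\|\varphi_t^\circ-\phi_n\|_+\to0 .
\]
We may therefore take $\varphi=\phi_n$ in \eqref{weak} and omit the term in
$\cA_0$. For $n=1$ this is immediate.

Let $\chi_M(n)$ equal $1$ for $n\le M$ and $0$ for $n\ge2M$, and be linear in
between. Summing over $n$ with these weights,
\[
\ip{\chi_M\phi}w=(\chi_M\phi,\phi)_+
+\sum_n\bigl(\chi_M(n+1)-\chi_M(n)\bigr)\ip{\cA_+\phi_n}{\phi_{n+1}} .
\]
The last sum is $O(M^{-1/2})$ by \eqref{sector}. In the collision part of
$(\chi_M\phi,\phi)_+$, replace $\chi_M(|A'|+|B|)$ by $\chi_M(|A'|+1)$. The error
involves only $|B|\ge2$. By \eqref{contact} it is at most
\[
\frac CM\Bigl(\sum_{n\le2M+|\Sigma|}\mathsf c_n\Bigr)^{1/2}\|\phi\|_+
=O(M^{-1/2}).
\]
Monotone convergence now gives $(\chi_M\phi,\phi)_+\to\|\phi\|_+^2$. \qed

\medskip
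\noindent{\bf Proof of Lemma \ref{temp}.}
Denote horizontal means by a bar, and put $\theta'=\theta-\bar\theta$. Since
$\bar u_3=0$,
\begin{align*}
\partial_t\cM\bar\theta&=\kappa\partial_3^2\bar\theta
-k\,\partial_3\overline{u_3\theta},\\
\partial_t\theta'+k\,u\cdot\nabla\theta'&=\kappa\Delta\theta'+kb\,u_3
-k\dv(u\bar\theta)+k\,\partial_3\overline{u_3\theta}.
\end{align*}
The one-dimensional Sobolev inequality gives
$\|\overline{u_3\theta}\|\le C\|\nabla u\|\|\theta\|$ and
$\|u\bar\theta\|\le C\|u\|\|\nabla\theta\|$. So both right sides belong to
$L^2(0,T;H^{-1})$. The first equation can be tested with $\bar\theta$. In the
second, $u\cdot\nabla\theta'\in L^1$. After mollifying in time, we can test it
with the truncation of $\theta'$ at levels $\pm n$. The transport term then
vanishes, because $\dv u=0$. Let $n\to\infty$ and add the two identities. The
remaining cubic terms are $k\int u_3\theta'\partial_3\bar\theta$ and
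$k\int\bar\theta\,u\cdot\nabla\theta'$, and they cancel. \qed

\section{Comments}

\noindent 1) Regular solutions.

\noindent Theorem \ref{th1} does not assert that the limit is unique, since
uniqueness of Leray--Hopf solutions is not available in three dimensions. As
long as \eqref{OB} has a regular solution, the usual weak--strong uniqueness
argument applies to \eqref{LH} and Lemma \ref{temp}. The theorem is then a law
of large numbers with exponential bounds.

\medskip
\noindent 2) Initial measures.

\noindent By the entropy inequality, Theorem \ref{th1} extends to initial laws
whose entropy relative to $\nu_{\zeta[u_0,\theta_0]/N}$ is $o(N)$. The
exponential bound is then replaced by convergence in probability.

\medskip
\noindent 3) Questions left open.

\noindent For $R\ge R_c+\ve_0$ we prove only that $\mu_N$ concentrates on
$\mathbb A$. To exclude the conduction state in that range by our argument, one
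would need to know that the solutions leaving it cannot come back. We also do
not determine which patterns in $\cN$ are selected. As in \cite{EMY2}, the
viscosity is only known to have cubic symmetry: we do not know whether $D'=0$.
Finally, our proofs are written for the slab, and other containers are not
treated.

\begin{thebibliography}{BEMM}

\bibitem[AEMN]{AEMN} L. Arkeryd, R. Esposito, R. Marra, A. Nouri,
\emph{Stability for Rayleigh--B\'enard convective solutions of the Boltzmann
equation}, arXiv:0812.3720.

\bibitem[BFO]{BFO} P. Bella, E. Feireisl, F. Oschmann, \emph{Rigorous
derivation of the Oberbeck--Boussinesq approximation revealing unexpected
term}, arXiv:2206.14041.

\bibitem[BL]{BL} J. Beltr\'an, C. Landim, \emph{A lattice gas model for the
incompressible Navier--Stokes equation}, arXiv:math/0611721.

\bibitem[BEM]{BEM} O. Benois, R. Esposito, R. Marra, \emph{Navier--Stokes limit
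for a thermal stochastic lattice gas}, J. Stat. Phys. \textbf{96} (1999).

\bibitem[BEMM]{BEMM} O. Benois, R. Esposito, R. Marra, M. Mourragui,
\emph{Hydrodynamics of a driven lattice gas with open boundaries: the
asymmetric simple exclusion}, arXiv preprint, February 2002.

\bibitem[DGLM]{DGLM} B. Desjardins, E. Grenier, P.-L. Lions, N. Masmoudi,
\emph{Incompressible limit for solutions of the isentropic Navier--Stokes
equations with Dirichlet boundary conditions}, J. Math. Pures Appl.
\textbf{78} (1999).

\bibitem[DC]{DC} C. R. Doering, P. Constantin, \emph{Variational bounds on
energy dissipation in incompressible flows. III. Convection}, Phys. Rev. E
\textbf{53} (1996).

\bibitem[ELM]{ELM} R. Esposito, J. L. Lebowitz, R. Marra, \emph{Solutions to
the Boltzmann equation in the Boussinesq regime}, arXiv:cond-mat/9709318.

\bibitem[EMY1]{EMY1} R. Esposito, R. Marra, H.-T. Yau, \emph{Diffusive limit of
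asymmetric simple exclusion}, Rev. Math. Phys. \textbf{6} (1994).

\bibitem[EMY2]{EMY2} R. Esposito, R. Marra, H.-T. Yau, \emph{Navier--Stokes
equations for stochastic particle systems on the lattice}, Comm. Math. Phys.
\textbf{182} (1996).

\bibitem[FW]{FW} M. I. Freidlin, A. D. Wentzell, \emph{Random perturbations of
dynamical systems}, Springer, 1984.

\bibitem[GHW]{GHW} B. Gess, D. Heydecker, Z. Wu,
\emph{Landau--Lifshitz--Navier--Stokes equations: large deviations and
relationship to the energy equality}, arXiv:2311.02223.

\bibitem[HLF]{HLF} D. d'Humi\`eres, P. Lallemand, U. Frisch, \emph{Lattice gas
models for 3D hydrodynamics}, Europhys. Lett. \textbf{2} (1986).

\bibitem[JM]{JM} M. Jara, O. Menezes, \emph{Non-equilibrium fluctuations of
interacting particle systems}, arXiv:1810.09526.

\bibitem[Jo]{Jo} D. D. Joseph, \emph{On the stability of the Boussinesq
equations}, Arch. Rational Mech. Anal. \textbf{20} (1965).

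\bibitem[LaY]{LaY} C. Landim, H.-T. Yau, \emph{Fluctuation--dissipation
equation of asymmetric simple exclusion processes}, Probab. Theory Related
Fields \textbf{108} (1997).

\bibitem[LeY]{LeY} T.-Y. Lee, H.-T. Yau, \emph{Logarithmic Sobolev inequality
for some models of random walks}, Ann. Probab. \textbf{26} (1998).

\bibitem[MW]{MW} T. Ma, S. Wang, \emph{Dynamic bifurcation and stability in the
Rayleigh--B\'enard convection}, Commun. Math. Sci. \textbf{2} (2004).

\bibitem[MTX]{MTX} P. van Meurs, K. Tsunoda, L. Xu, \emph{Derivation of the
incompressible Navier--Stokes equations from a weakly asymmetric lattice gas},
arXiv:2612.30269.

\bibitem[QY]{QY} J. Quastel, H.-T. Yau, \emph{Lattice gases, large deviations,
and the incompressible Navier--Stokes equations}, Ann. of Math. \textbf{148}
(1998).

\bibitem[SVY]{SVY} S. Sethuraman, S. R. S. Varadhan, H.-T. Yau, \emph{Diffusive
limit of a tagged particle in asymmetric simple exclusion processes}, Comm.
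Pure Appl. Math. \textbf{53} (2000).

\bibitem[Si]{Si} A. B. Simas, \emph{Hydrodynamic limit for a boundary driven
stochastic lattice gas model with many conserved quantities}, arXiv:0911.4423.

\end{thebibliography}

\end{document}
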